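\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amscd}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{exm}[equation]{Example}
\newtheorem{cnstr}[equation]{Construction}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\St}{\mathcal{A}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Spec}{Spec}
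\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}

\title{Infinitely many motivic spheres are $H$-spaces in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which motivic spheres are $H$-spaces in characteristic $2$. In contrast with Adams' Hopf invariant one theorem there are infinitely many: apart from seven classical examples, they are the spheres $S^{a,b}$ with $a$ odd and $a>2b>0$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Rationally, every odd-dimensional sphere is an abelian group.
Integrally, Adams \cite{adams-hopf} proved that only $S^0,S^1,S^3$ and $S^7$ admit even a unital multiplication.
The obstruction lives at the prime $2$.
Over a field of characteristic $\ne 2$, the $2$-adic \'etale realization transports it to motivic homotopy theory, so only finitely many motivic spheres can be $H$-spaces.

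In characteristic $2$ this realization is unavailable.
We solve the problem in this case, and find that Adams' theorem fails: for $a \ge 2b>0$, the answer for the \emph{integral} motivic sphere $S^{a,b}$ is the same as for the \emph{rational} sphere $S^a$.

The precise statement is in \S\ref{sub:main}, and its relation to earlier work is discussed in \S\ref{sub:background}.

\subsection{Main result} \label{sub:main}
For $a \ge b \ge 0$ put $S^{a,b} = S^{a-b} \wedge \Gm^{\wedge b}$.
A pointed motivic space $X$ is an \emph{$H$-space} if the fold map $X \vee X \to X$ extends to a map $\mu: X \times X \to X$.
We call $\mu$ \emph{homotopy commutative} if it is homotopic to its composite with the switch.

\begin{thm}[see Theorems \ref{thm:exist} and \ref{thm:nonexist}] \label{thm:main}
Let $S$ be a non-empty $\F_2$-scheme.
Then $S^{a,b} \in \Spc(S)_*$ is an $H$-space if and only if
\begin{enumerate}
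\item $a$ is odd and $a > 2b > 0$, or
\item $(a,b)$ is one of $(0,0)$, $(1,0)$, $(3,0)$, $(7,0)$, $(1,1)$, $(3,2)$, $(7,4)$.
\end{enumerate}
In case (1) the multiplication can be chosen homotopy commutative.
\end{thm}

No localization or completion is involved.
The spheres in (2) are the four topological examples together with $\Gm$, $\mathrm{SL}_2$ and the split octonions of norm one; these are $H$-spaces over any base \cite{dugger-isaksen}.

\begin{exm}
Over $\F_2$ the sphere $\Sigma^{2n}\Gm$ is a homotopy commutative $H$-space for every $n \ge 0$.
In topology, a connected finite complex with a homotopy commutative multiplication is a torus \cite{hubbuck}.
\end{exm}

\begin{exm}
For all $m>b>0$ there is a map $S^{4m-1,2b} \to S^{2m,b}$ of Hopf invariant one over $\F_2$.
That is, in the integral motivic cohomology of its cofiber, the square of the bottom class is the top class, up to sign (see Lemma \ref{lem:hopf}).
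\end{exm}

Serre's decomposition of the loop space of an even sphere requires inverting $2$, except in three dimensions.
In our situation it holds integrally.

\begin{cor}[see Proposition \ref{prop:serre}]
Let $k$ be a perfect field of characteristic $2$ and $m>b>0$.
Then \[ \Omega S^{2m,b} \simeq S^{2m-1,b} \times \Omega S^{4m-1,2b} \in \Spc(k)_*. \]
\end{cor}

\begin{rmk}
After inverting $3$, the spheres in case (1) become abelian groups in the homotopy category (Proposition \ref{prop:assoc}).
We do not prove anything about higher associativity.
In particular we leave open whether all of them are $2$-locally loop spaces.
\end{rmk}

\subsection{Background} \label{sub:background}
The motivic Hopf maps attached to $\Gm$, $\mathrm{SL}_2$ and the octonions were studied by Dugger--Isaksen \cite{dugger-isaksen}.
Balderrama--Culver--Quigley \cite{BCQ} investigated the motivic Hopf invariant one problem over fields of characteristic $\ne 2$, and classified there the spheres represented by a smooth scheme with a unital product.

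Our starting point is Bachmann's theorem \cite{bachmann} that the $p$-local stable motivic category of an $\F_p$-scheme is $\Z$-linear.
He deduces it from the contractibility of \'etale classifying spaces of $p$-groups, an observation going back to Morel--Voevodsky \cite{MV}.
His motivation was the Hopkins--Morel problem, which Bachmann--Hopkins \cite{BH} have since solved.
They show that $p$-locally in characteristic $p$, \'etale extended powers of cellular motives are derived symmetric powers.
They also remark that this homotopy theory seems to resemble rational homotopy theory, in ways not yet understood.
Theorem \ref{thm:main} is an unstable and integral instance of this resemblance, and shows that for spheres it ends at the line $a=2b$.

The idea of exploiting contractible classifying spaces is taken from \cite{bachmann}.
Our Proposition \ref{prop:D} is an unstable version, for squares, of the description of extended powers in \cite{BH}.
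We expect that for $a=2b+1$ and $b \ge 2$, a $2$-local multiplication can also be extracted from their description.
The proofs below do not use the results of \cite{BH}.

\subsection{Where does the multiplication come from?}
In topology, the fold map of a space $Y$ extends to a map from $Y \times Y$ to the symmetric square of $Y$.
In a range of dimensions, one can deform this map into $Y$ as soon as the induced map $Y \wedge Y \to (Y \wedge Y)/C_2$ is null.
For $Y=S^c$ the latter is a suspension of the double cover $S^{c-1} \to \RP^{c-1}$ \cite{JTTW}.
If $c$ is odd, the double cover is zero in reduced homology, but it is stably null only for $c=1,3,7$.

In characteristic $2$ the group $C_2$ acts freely on $\A^1$, with quotient $\A^1$.
Twisting $X \times X$ by this torsor produces a substitute for the symmetric square of a motivic space $X$.
On constant spaces it recovers the usual one.
It treats the Tate sphere $T$ as if $C_2$ acted trivially on $T \wedge T$, because vector bundles on $\A^1$ are trivial.
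For $X = S^c \wedge T^{\wedge b}$, the obstruction is therefore a suspension of \[ T^{\wedge 2b} \wedge (S^{c-1} \to \RP^{c-1}). \]
For $c$ odd, Bachmann's theorem implies that this map is null for $b$ sufficiently large.
To reach every $b \ge 1$, we show that a single copy of $T$ kills the Kahn--Priddy map, and then use the Adams spectral sequence.

The same construction shows that a motivic cohomology class of bidegree $(m,b)$ with $m<2b$ has square zero modulo $2$.
This excludes all spheres with $a<2b-1$.

\subsection{Organization}
The substitute for the symmetric square is constructed in \S\ref{sec:squares}.
The stable obstruction is shown to vanish in \S\ref{sec:KP}, and \S\ref{sec:conn} supplies the connectivity estimates which turn this into an unstable statement.
Both halves of Theorem \ref{thm:main} are proved in \S\ref{sec:main}.
Associativity and the splitting of loop spaces are treated in \S\ref{sec:complements}.

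\subsection{Notation and conventions}
Unless stated otherwise, $k$ is a perfect field of characteristic $2$.
We write $\Spc(S)_*$ for the $\infty$-category of pointed motivic spaces over $S$, and $\SH^{S^1}(k)$ for the stabilization of $\Spc(k)_*$.
Spaces and spectra are regarded as constant motivic objects.
We put $T = \A^1/(\A^1 \setminus 0) \simeq (\PP^1,\infty) \simeq S^{2,1}$ and abbreviate $T^{\wedge b}$ to $T^b$.
For a smooth morphism $f$, the left adjoint of $f^*$ on pointed spaces is denoted $f_\sharp$.
A \emph{$C_2$-object} is a functor out of $BC_2$.
A map is \emph{$n$-connected} if its fibers are $(n-1)$-connected.

\section{Artin--Schreier symmetric squares} \label{sec:squares}
Consider \[ q: E = \Spec k[y] \to B = \Spec k[t], \quad t = y^2+y, \qquad\text{and}\qquad \pi: B \to \Spec k. \]
The morphism $q$ is a $C_2$-torsor, the generator acting by $y \mapsto y+1$.

We use the following facts about the pushforward and the norm $q_*, q_\otimes: \Spc(E)_* \to \Spc(B)_*$; see \cite[\S\S2--3]{norms}.
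Both functors preserve sifted colimits and the point.
On smooth affine schemes $q_*$ is the Weil restriction $R_q$, and $q_\otimes(U_+) = (R_qU)_+$.
The functor $q_\otimes$ is symmetric monoidal, and sends the Thom space of a vector bundle $V$ to the Thom space of $q_*V$.

\begin{lem} \label{lem:cofiber}
There is a cofiber sequence \[ q_\sharp X_E \to q_* X_E \to q_\otimes X_E, \] natural in $X \in \Spc(k)_*$.
Its pullback along $q$ is $(X \vee X \to X \times X \to X \wedge X)_E$, and the deck transformation acts by exchanging the two copies of $X$.
\end{lem}
\begin{proof}
All the functors involved preserve sifted colimits and are compatible with motivic localization.
By \cite[Lemma 2.1]{norms} it is therefore enough to work with the objects $X = U_+$, for $U$ smooth and affine, and pointed maps between them.
In this case $q_*X_E = (X \times X \times E)/C_2$.
The decomposition $X \times X = (U^2 \amalg U \amalg U)_+$ gives \[ q_*X_E = R_q(U_E) \amalg U_E \amalg B. \]
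The part $U_E \amalg B$, which comes from $X \vee X$, is the subfunctor $q_\sharp X_E$, and the quotient is $q_\otimes X_E$.
\end{proof}

\begin{cnstr} \label{cnstr:D}
For $Z \in \Spc(B)_*$ the counit induces a natural map of $C_2$-objects \[ \epsilon_Z: \pi_\sharp q_\sharp q^* Z \to \pi_\sharp Z, \] where $C_2$ acts by deck transformations on the source and trivially on the target.
Suppose that $q^*Z \simeq W_E$ equivariantly, for a $C_2$-object $W$ of $\Spc(k)_*$.
Then the source of $\epsilon_Z$ is $W \wedge E_+$, and the projection $W \wedge E_+ \to W$ is an equivalence of $C_2$-objects since $E \cong \A^1$.

For $X \in \Spc(k)_*$ put \[ P(X) = \pi_\sharp q_* X_E \qquad\text{and}\qquad D(X) = \pi_\sharp q_\otimes X_E. \]
We have $\pi_\sharp q_\sharp X_E = X \wedge E_+ \simeq X$.
Applying $\epsilon$ to the sequence of Lemma \ref{lem:cofiber}, we obtain a map of cofiber sequences of $C_2$-objects
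\begin{equation} \label{eq:ladder}
\begin{CD}
X \vee X @>>> X \times X @>>> X \wedge X \\
@V{\text{fold}}VV @VVV @VV{\epsilon}V \\
X @>>> P(X) @>>> D(X),
\end{CD}
\end{equation}
with trivial action on the bottom row.
\end{cnstr}

\begin{prop} \label{prop:D}
Let $Y$ be a finite pointed simplicial set, $b \ge 0$ and $X = Y \wedge T^b$.
As a map of $C_2$-objects, $\epsilon: X \wedge X \to D(X)$ is equivalent to \[ (Y \wedge Y) \wedge T^{2b} \to \big((Y \wedge Y)/C_2\big) \wedge T^{2b}. \]
Here $(Y \wedge Y)/C_2$ is the strict orbit space, and $C_2$ acts trivially on $T^{2b}$.
\end{prop}
\begin{proof}
The vector bundle $q_*\mathcal O_E$ is free on $1,y$.
Hence $q_\otimes X_E \simeq q_\otimes Y_E \wedge \pi^* T^{2b}$.
By the projection formula, $\epsilon_{Z \wedge \pi^*T^{2b}} \simeq \epsilon_Z \wedge T^{2b}$ for every $Z$.
We may thus assume that $b=0$.

If $Y = I_+$ is a finite pointed set, then $\epsilon$ is the quotient map \[ (I^2 \times E)_+ \to \big((I^2 \times E)/C_2\big)_+. \]
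Projecting away from $E$ maps this to $I^2_+ \to (I^2/C_2)_+$, equivariantly and naturally in pointed maps.
The fibers of the projections are copies of $E$ or of $B$, so both projections are motivic equivalences.
Now take geometric realizations.
\end{proof}

\begin{exm} \label{ex:sphere}
Let $c \ge 1$ and let $\sigma$ be the real sign representation of $C_2$.
Then $S^c \wedge S^c \cong S^c \wedge S^{c\sigma}$, and $S^{c\sigma}$ is the unreduced suspension of $S^{c-1}$ with the antipodal action.
It follows that \[ (S^c \wedge S^c)/C_2 \simeq \Sigma^{c+1} \RP^{c-1}, \] and that the quotient map is the $(c+1)$-fold suspension of the double cover $S^{c-1} \to \RP^{c-1}$.
In particular the quotient map is zero on reduced mod $2$ homology.
\end{exm}

\section{The Kahn--Priddy map} \label{sec:KP}
Let $\tr: \Sigma^\infty_+ BC_2 \to \Ss$ be the transfer, obtained by taking homotopy orbits of the diagonal $\Ss \to \Ss \oplus \Ss$.
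Let $\lambda: \Sigma^\infty \RP^\infty \to \Ss$ be its restriction to the fiber of the projection $\Sigma^\infty_+ BC_2 \to \Ss$.
This is the map of Kahn--Priddy \cite{kahn-priddy}.
We denote its cofiber by $C$.

\begin{prop} \label{prop:KP}
The map $T \wedge \lambda$ is null in $\SH^{S^1}(k)$.
Equivalently, $T \to T \wedge C$ admits a retraction.
\end{prop}
\begin{proof}
The function $y$ embeds $E$ into $\A^1_B \subset \PP^1_B$ as a closed subscheme with trivial normal bundle.
Homotopy purity \cite{MV} yields a collapse map \[ \tau: T_B \simeq (\PP^1_B,\infty) \to \PP^1_B/(\PP^1_B \setminus E) \simeq q_\sharp T_E. \]
Naturality of $\epsilon$ gives a commutative square of $C_2$-objects
\begin{equation*}
\begin{CD}
T @>{\tau'}>> T \vee T \\
@V{\id}VV @VV{\text{fold}}V \\
T @>{\pi_\sharp \tau}>> T,
\end{CD}
\end{equation*}
in which $C_2$ exchanges the summands of $T \vee T$ and acts trivially elsewhere.
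The fold map induces an equivalence $(T \vee T)_{hC_2} \simeq T$.
Hence $\tau'_{hC_2}: T \wedge BC_{2+} \to T$ factors through the projection $T \wedge BC_{2+} \to T$.

After pullback along $q$, the subscheme $E \subset \PP^1_B$ becomes the union of the sections $y$ and $y+1$.
The first component $u: T \to T$ of $\tau'$ is thus given by collapsing the complement of one section.
That complement is an affine line, so $u$ is an equivalence.
In $\SH^{S^1}(k)$ the $C_2$-object $T \vee T$ is coinduced, so an equivariant map into it is determined by its first component.
Consequently $\tau'$ is the composite of $u$ and the diagonal, and $\tau'_{hC_2} \simeq u \wedge \tr$.
We deduce that $T \wedge \tr$ factors through the projection, which implies the claim.
\end{proof}

The next lemma is purely topological.
It is a variation on the classical argument that a Thom spectrum splits if the Steenrod algebra acts freely on its Thom class.
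We write $H^*$ for mod $2$ cohomology, $\St$ for the Steenrod algebra, and $\St(n) \subset \St$ for the finite Hopf subalgebra generated by $\mathrm{Sq}^1, \dots, \mathrm{Sq}^{2^n}$.

\begin{lem} \label{lem:top}
Let $m \ge 1$, $L = \Sigma^\infty \RP^{2m}$, and let $f: K \to L$ be a map from a finite spectrum with $H^*f = 0$.
Then the composite $K \to L \to L \wedge C^{\wedge r}$ is null for $r$ large enough.
\end{lem}
\begin{proof}
Put $M = \Ss/2$, and let $v_r \in H^0(M \wedge C^{\wedge r})$ be the generator.

\emph{Step 1: given $n$, the algebra $\St(n)$ acts freely on $v_r$ for $r$ large.}
The cofiber of $\tr$ is $\Sigma \RP_{-1}^\infty$, where $H^*\RP_{-1}^\infty = x^{-1}\F_2[x]$.
The module $H^*C$ is the quotient of $H^*\Sigma\RP_{-1}^\infty$ by the class in degree $1$.
Define elements $c_j$ of the dual Steenrod algebra $\St_* = \F_2[\xi_1,\xi_2,\dots]$ by \[ \sum_{j \ge 0} c_j x^j = \Big(\sum_{i \ge 0} \xi_i x^{2^i-1}\Big)^{-1}, \qquad \xi_0=1. \]
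Milnor's coaction $x \mapsto \sum x^{2^i} \otimes \xi_i$ \cite{milnor} shows that $\theta(x^{-1}) = \langle \theta, c_j \rangle x^{j-1}$ for $\theta \in \St$ of degree $j$.
By the Cartan formula, the dual of the map $\St \to H^*(M \wedge C^{\wedge r})$, $\theta \mapsto \theta v_r$, has image spanned by the products \[ \xi_1^e c_{j_1} \cdots c_{j_r}, \qquad e \in \{0,1\}, \quad j_1, \dots, j_r \ne 1. \]
Since $c_{2^i-1} \equiv \xi_i$ modulo decomposables, $\St_* = \F_2[\xi_1, c_3, c_7, \dots]$.
Moreover $c_0=1$ and $c_2 = \xi_1^2$.
Thus in any fixed range of degrees the products span $\St_*$ once $r$ is large, and the claim follows.

\emph{Step 2: given $n$, there is $r_0$ such that $H^*(L \wedge C^{\wedge r_0}) \to H^*L$ factors through a projective $\St(n)$-module.}
Choose $r$ as in Step 1 and put $N = H^*(M \wedge C^{\wedge r})$.
Since $\St(n)$ is self-injective, there is a graded $\St(n)$-linear retraction $\rho: N \to \St(n)v_r$.
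Since $H^1C=0$, the inclusion $\St(n)v_r \subset N$ is an equality in degrees $0$ and $1$.
The module $H^*M$ is concentrated in these degrees, so the restriction $N \to H^*M$ factors through $\rho$.

In other words, if $g: H^*C^{\wedge r} \to \F_2$ denotes the restriction, then $H^*M \otimes g$ is zero in the stable module category of $\St(n)$.
In this category, if $N_1 \to N_2 \to N_3$ is an exact triangle with $N_1 \otimes g^{\otimes i} = 0$ and $N_3 \otimes g^{\otimes j} = 0$, then $N_2 \otimes g^{\otimes (i+j)} = 0$.
The even skeleta of $\RP^{2m}$ give $H^*L$ a filtration with $m$ subquotients, each a shift of $H^*M$.
So $r_0 = mr$ works.

\emph{Step 3: conclusion.}
Put $Z_r = K^\vee \wedge L \wedge C^{\wedge r}$, where $K^\vee$ is the dual of $K$, and view $f$ as an element of $\pi_0 Z_0$.
It has positive Adams filtration because $H^*f=0$.
The $Z_r$ are bounded below, uniformly in $r$, and their homotopy groups are finite $2$-groups.
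Hence the Adams spectral sequences \[ \Ext^{s,s}_{\St}(H^*Z_r, \F_2) \Rightarrow \pi_0 Z_r \] converge.
The module $H^*L$ is free over $\St(0)$, and therefore so is $H^*Z_r$.
Adams' vanishing line for $\St(0)$-free modules \cite{adams-periodicity} depends only on the connectivity of the module.
It provides $s_0$, independent of $r$, such that the displayed groups vanish for $s>s_0$.

Since $\St(n)$ and $\St$ agree in degrees $<2^{n+1}$, we can choose $n$ such that \[ \Ext^{s,s}_{\St}(H^*Z_r, \F_2) \cong \Ext^{s,s}_{\St(n)}(H^*Z_r, \F_2) \quad\text{for all $s \le s_0$ and all $r$.} \]
Let $r_0$ be as in Step 2.
The tensor product of a projective $\St(n)$-module with any module is projective.
So $Z_r \to Z_{r+r_0}$ induces zero on these groups for $0<s\le s_0$, and it strictly raises the filtration of every nonzero element of $\pi_0$ of positive filtration.
It follows that $f$ maps to zero in $\pi_0 Z_{s_0r_0}$.
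\end{proof}

\begin{cor} \label{cor:null}
Let $f$ be as in Lemma \ref{lem:top}.
Then $T \wedge f$ is null in $\SH^{S^1}(k)$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:KP}, each map $T \wedge L \wedge C^{\wedge r} \to T \wedge L \wedge C^{\wedge (r+1)}$ has a retraction.
Hence so does $T \wedge L \to T \wedge L \wedge C^{\wedge r}$, and we conclude by Lemma \ref{lem:top}.
\end{proof}

\section{Connectivity estimates} \label{sec:conn}
We need the following results of Morel \cite[Theorems 6.38, 6.53, 6.13 and 6.61]{morel}.
They hold over any perfect field; for finite fields see also \cite{hogadi-kulkarni}.
\begin{enumerate}
\item[(M1)] Motivic localization preserves $n$-connected Nisnevich sheaves of pointed spaces.
\item[(M2)] Motivic localization preserves fiber sequences of connected sheaves with simply connected base.
\item[(M3)] If $Z \in \Spc(k)_*$ is $n$-connected, then $[S^i \wedge \Gm^{\wedge j}, Z] = *$ for $i \le n$ and all $j \ge 0$.
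\item[(M4)] If $Z \in \Spc(k)_*$ is $n$-connected with $n \ge 1$, then $Z \to \Omega^\infty_{S^1}\Sigma^\infty_{S^1} Z$ is $(2n+1)$-connected.
\end{enumerate}

We say that $X \to Q$ has \emph{relative dimension $\le n$} if $Q$ is obtained from $X$ by successively attaching finitely many cones on spheres $S^{i-1} \wedge \Gm^{\wedge j}$ with $1 \le i \le n$.
By (M3) and induction on the cones, lifts exist in any commutative square from such a map to an $n$-connected map.

The first part of the next lemma is a form of the motivic Blakers--Massey theorem (compare \cite{asok-fasel}).

\begin{lem} \label{lem:compress}
Let $X \to P \to D$ be a cofiber sequence in $\Spc(k)_*$.
Assume that $X$ is $r$-connected, $P$ is simply connected and $D$ is $s$-connected, where $r,s \ge 1$.
\begin{enumerate}
\item The map $X \to \fib(P \to D)$ is $(r+s)$-connected.
\item Let $X \to Q$ have relative dimension $\le \min(r+s,2s)$.
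Suppose given a map $Q \to P$ under $X$ such that the induced map $Q/X \to D$ is null in $\SH^{S^1}(k)$.
Then $X \to Q$ admits a retraction.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $X \to P$ is $m$-connected for some $m \ge 1$; this certainly holds for $m=1$.
Let $D'$ be its cofiber in Nisnevich sheaves, so that $D'$ is simply connected and $D$ is its motivic localization.
The classical Blakers--Massey theorem, applied on stalks, shows that $X \to \fib(P \to D')$ is $(r+m)$-connected.
In particular its target is simply connected.
By (M2) the motivic localization of this target is $\fib(P \to D)$.
By (M1) and (M2), the map $X \to \fib(P \to D)$ is then $(r+m)$-connected.

As $\fib(P \to D) \to P$ is $s$-connected, $X \to P$ is in fact $\min(r+m,s)$-connected.
Repeating the argument, we may take $m=s$.

(2) By (M4) the map $Q/X \to D$ is already null in $\Spc(k)_*$.
A nullhomotopy lifts $Q \to P$ to a map $Q \to \fib(P \to D)$ under $X$.
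By (1) this lifts further to a map $Q \to X$ under $X$.
\end{proof}

\section{Main result} \label{sec:main}
Base change preserves finite products, wedges and spheres.
It thus suffices to construct multiplications over $\F_2$, and to rule them out over algebraically closed fields.

\subsection{Existence}
\begin{thm} \label{thm:exist}
Let $a$ be odd and $a>2b>0$.
Then $S^{a,b} \in \Spc(k)_*$ is a homotopy commutative $H$-space.
\end{thm}
\begin{proof}
Put $c=a-2b$ and $X = S^{a,b} = S^c \wedge T^b$.
For a pointed $C_2$-object $W$, write $W^\flat = (W \wedge S^1_+)_{hC_2}$, where $S^1$ has the antipodal action.
This is the reduced mapping torus of the involution.
There are natural maps $W \to W^\flat \to W_{hC_2}$, and the first one is homotopic to its composite with the involution.
Define \[ Q = (X \times X)^\flat \amalg_{(X \vee X)^\flat} X, \] using the fold map.
For any retraction of $X \to Q$, the composite $X \times X \to Q \to X$ is a homotopy commutative multiplication.
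Diagram \eqref{eq:ladder} provides a map $Q \to P(X)$ under $X$, and we verify the hypotheses of Lemma \ref{lem:compress}(2).

\emph{Connectivity.}
The space $X$ is $r$-connected for $r = c+b-1 \ge 1$.
By Proposition \ref{prop:D} and Example \ref{ex:sphere} we have $D(X) \simeq \Sigma^{c+1}\RP^{c-1} \wedge T^{2b}$, which is $s$-connected for $s=c+2b+1$.
Being a double suspension, $X$ is the realization of a simplicial object which is a point in degrees $0$ and $1$.
The functor $P$ preserves sifted colimits and the point, so the same is true of $P(X)$.
Hence $P(X)$ is simply connected, by (M1).

\emph{Dimension.}
Write $X = \Sigma A$.
Then $X \times X$ is obtained from $X \vee X$ by attaching the cone on the join $A * A \simeq S^{2c+2b-1} \wedge \Gm^{\wedge 2b}$.
Passing to mapping tori adds one further cone, on $S^{2c+2b} \wedge \Gm^{\wedge 2b}$.
So $X \to Q$ has relative dimension $\le 2c+2b+1$.
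Since $b \ge 1$, this is at most $r+s = 2c+3b$, and it is less than $2s = 2c+4b+2$.

\emph{The obstruction.}
By Proposition \ref{prop:D}, the map $Q/X \simeq (X \wedge X)^\flat \to D(X)$ is equivalent to $f \wedge T^{2b}$, where \[ f: (S^c \wedge S^c)^\flat \to \Sigma^{c+1}\RP^{c-1} \] is a map of finite complexes extending the quotient map on $S^c \wedge S^c$.
If $c=1$, the target is contractible.
Let $c \ge 3$.
Apart from the base point, the source of $f$ has one cell in each of the dimensions $2c$ and $2c+1$, and the target has dimension $2c$.
So Example \ref{ex:sphere} implies that $f$ is zero on reduced mod $2$ cohomology.
As $c-1$ is even, Corollary \ref{cor:null} shows that $f \wedge T^{2b}$ is null in $\SH^{S^1}(k)$.
\end{proof}

\subsection{Non-existence}
We first show that squares vanish below the line $m=2b$.

\begin{prop} \label{prop:square}
Let $Z \in \Spc(k)_*$, $b \ge 0$ and $x \in \widetilde H^{m,b}(Z,\Z)$ with $m<2b$.
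Then the image of $x^2$ in $\widetilde H^{2m,2b}(Z,\Z/2)$ is zero.
\end{prop}
\begin{proof}
Put $i=2b-m>0$, and view $x$ as a map of motivic spectra $\Sigma^\infty(S^i \wedge Z) \to T^b \wedge H\Z$.
The norm $q_\otimes$ extends to motivic spectra and $H\Z$ is a normed spectrum \cite[\S\S4, 13, 14]{norms}.
In particular there is a map $q_\otimes H\Z_E \to H\Z_B$ whose pullback along $q$ is the multiplication.
Applying $q_\otimes$ to $x$ we thus get a class in $\widetilde H^{4b,2b}(D(S^i \wedge Z),\Z)$ whose pullback along $\epsilon$ is the external square of $x$.

The pullback along $q$ of the map $Z_B \to q_*Z_E \to q_\otimes Z_E$ is the reduced diagonal of $Z$.
Smashing with $q_\otimes S^i$ and applying $\pi_\sharp$, we obtain a map $D(S^i) \wedge Z \to D(S^i \wedge Z)$ which is compatible, via $\epsilon$, with this diagonal.
It follows that $x^2$ lies in the image of \[ (\epsilon \wedge Z)^*: \widetilde H^{4b,2b}(D(S^i) \wedge Z, \Z) \to \widetilde H^{4b,2b}(S^{2i} \wedge Z, \Z) = \widetilde H^{2m,2b}(Z,\Z). \]
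By Proposition \ref{prop:D} and Example \ref{ex:sphere}, $\epsilon: S^{2i} \to D(S^i)$ is a map of constant spaces which is null on reduced $\F_2$-chains.
Hence $(\epsilon \wedge Z)^*$ is zero with $\Z/2$-coefficients.
\end{proof}

The relation between multiplications and squares is classical \cite[Chapter I, \S5]{steenrod-epstein}.

\begin{lem} \label{lem:hopf}
Let $(X,\mu)$ be an $H$-space in $\Spc(k)_*$, and let $R$ be the cofiber of the Hopf construction $h: X * X \to \Sigma X$, so that $R/\Sigma X \simeq \Sigma X \wedge \Sigma X$.
Let $x$ be a class in the reduced cohomology of $R$ with respect to a motivic ring spectrum, and let $\bar x$ be its restriction to $\Sigma X$.
Then $x^2$ is, up to sign, the pullback of the external square of $\bar x$.
\end{lem}
\begin{proof}
We perform the usual constructions sectionwise.
Write $X * X = (X \times CX) \cup (CX \times X)$ and $\Sigma X = C_+ \cup C_-$, where $CX$ and $C_\pm$ are cones on $X$.
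The map $h$ extends $\mu$ and sends the two halves of the join to $C_+$ and $C_-$.
Then $R = \Sigma X \cup_h (CX \times CX)$.

The class $x$ lifts to classes $x_\pm$ of the pairs $(R,C_\pm)$, and $x^2$ is the image of the class $x_+x_-$ of the pair $(R,\Sigma X)$.
Since $\mu$ is unital, the pullback of $x_+$ to $(CX \times CX, X \times CX) \simeq (CX \times *, X \times *)$ is $\pm\bar x$.
The same holds for $x_-$ and the second factor.
Thus $x_+x_- = \pm\,\bar x \times \bar x$.
\end{proof}

\begin{thm} \label{thm:nonexist}
If $X = S^{a,b} \in \Spc(k)_*$ is an $H$-space, then $(a,b)$ is one of the pairs listed in Theorem \ref{thm:main}.
\end{thm}
\begin{proof}
Suppose first that $b=0$.
Constant sheaves are $\A^1$-invariant, so taking sections over $k$ makes the topological sphere $S^a$ an $H$-space.
Hence $a \in \{0,1,3,7\}$ by \cite{adams-hopf}.
From now on $b \ge 1$.
We repeatedly use that the motivic cohomology of $k$ vanishes in negative weights.

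\emph{The case $a \ge 2b$.}
We must show that $a$ is odd.
Let $x \in \widetilde H^{a,b}(X,\Z)$ be the generator.
Since $X$ is a suspension, $x^2=0$.
Since $\widetilde H^{a,b}(X \wedge X,\Z)=0$, we have $\mu^*x = x_1+x_2$, where $x_1,x_2$ are the pullbacks along the projections.
If $a$ were even we would get $0 = (x_1+x_2)^2 = 2x_1x_2$.
But $x_1x_2$ generates the summand $\widetilde H^{2a,2b}(X \wedge X,\Z) = \Z$ of the cohomology of $X \times X$.

\emph{The case $a<2b-1$.}
Consider the cofiber sequence $S^{2a+1,2b} \xrightarrow{h} S^{a+1,b} \to R$ of Lemma \ref{lem:hopf}.
The map $H\Z \wedge h$ is an element of $H^{-a,-b}(k,\Z)=0$.
So the reduced motivic cohomology of $R$, with coefficients in $\Z$ or $\Z/2$, is free over that of $k$ on classes $x$ and $z$ of bidegrees $(a+1,b)$ and $(2a+2,2b)$.
By Lemma \ref{lem:hopf} we have $x^2=\pm z$.
Since $a+1<2b$, this contradicts Proposition \ref{prop:square}.

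\emph{The case $a=2b-1$.}
Here we follow Adams--Atiyah \cite{adams-atiyah}.
The space $R$ has cells $T^b$ and $T^{2b}$, and $\KGL \wedge h$ is an element of $K_{-1}(k)=0$.
Hence $\widetilde K_0(R)$ is free abelian on classes $x$ and $z$ corresponding to the two cells, and $x^2 = \pm z$ by Lemma \ref{lem:hopf}.
The ring $K_0$ of a motivic space over $k$ is naturally a special $\lambda$-ring \cite{riou}, and the Adams operation $\psi^n$ acts on $\widetilde K_0(T^j)$ by $n^j$.
Thus \[ \psi^n x = n^b x + m_n z \quad\text{and}\quad \psi^n z = n^{2b} z \] for some integers $m_n$.
The congruence $\psi^2 x \equiv x^2 \pmod 2$ shows that $m_2$ is odd.
The relation $\psi^2\psi^3 = \psi^3\psi^2$ gives \[ 2^b(2^b-1)m_3 = 3^b(3^b-1)m_2. \]
So $2^b$ divides $3^b-1$.
The $2$-adic valuation of $3^b-1$ is $1$ for $b$ odd and $2+v_2(b)$ for $b$ even, which leaves $b \in \{1,2,4\}$.
\end{proof}

\section{Complements} \label{sec:complements}
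Throughout this section $X=S^{a,b}$ with $a$ odd and $a>2b>0$, and $\mu$ is a multiplication as in Theorem \ref{thm:exist}.
In \S\ref{sub:assoc} we bound the failure of associativity of $\mu$, and in \S\ref{sub:serre} we split $\Omega\Sigma X$.
Both arguments adapt standard ones from the theory of $H$-spaces.

The two shearing maps $X \times X \to X \times X$ induce isomorphisms on homotopy sheaves.
As $X$ is simply connected, they are equivalences.
So $\mu$ gives each set $[Z,X]$ a unital product with unique division.

\subsection{Associativity} \label{sub:assoc}
\begin{prop} \label{prop:assoc}
The localization $X[1/3]$ is an abelian group in the homotopy category of $\Spc(k)_*$.
\end{prop}
\begin{proof}
Let $f = \mu \circ (\mu \times \id): X^3 \to X$, and let $\gamma$ be the cyclic permutation $(x,y,z) \mapsto (y,z,x)$.
By commutativity, $f\gamma \simeq \mu \circ (\id \times \mu)$.
Write $f\gamma = f \cdot d$ with $d \in [X^3,X]$.
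On each of the three coordinate copies of $X^2$, both $f$ and $f\gamma$ restrict to $\mu$, so $d$ restricts to the trivial map.

Let $F_1 \subset F_2 \subset X^3$ be the wedge and the fat wedge.
The inclusions $X \vee X \to X^2$ and $F_2 \to X^3$ split after one suspension.
Hence $[X^{\wedge n},X] \to [X^n,X]$ has trivial kernel for $n=2,3$.
The map $d|_{F_2}$ factors through $F_2/F_1$, a wedge of three copies of $X^{\wedge 2}$, and by the case $n=2$ it is trivial.
Thus $d$ is pulled back from an element $\alpha$ of the abelian group $[X^{\wedge 3},X]$.

Since $X^3$ is obtained from $F_2$ by attaching a cone, this group acts on $[X^3,X]$ through the pinch map.
As $\mu$ extends the fold map, an element acts by multiplication with its pullback to $X^3$.
The cyclic permutation of $X^{\wedge 3}$ is homotopic to the identity, since this holds for $S^1$ and for $T$.
Therefore $f = f\gamma^3$ is the result of letting $3\alpha$ act on $f$.
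Unique division and the case $n=3$ give $3\alpha=0$.

On simply connected motivic spaces, inverting $3$ preserves finite products and inverts $3$ in the homotopy sheaves \cite{AFH}.
So $\alpha$ vanishes in $X[1/3]$, and the induced multiplication is associative.
Inverses exist because the shearing maps are equivalences.
\end{proof}

\subsection{Loops on even spheres} \label{sub:serre}
\begin{prop} \label{prop:serre}
There is a fiber sequence $S^{a,b} \to S^{2a+1,2b} \xrightarrow{h} S^{a+1,b}$ in $\Spc(k)_*$, and \[ \Omega S^{a+1,b} \simeq S^{a,b} \times \Omega S^{2a+1,2b}. \]
\end{prop}
\begin{proof}
The Hopf construction is obtained by taking pushouts of the rows of
\begin{equation*}
\begin{CD}
X @<{\mathrm{pr}_1}<< X \times X @>{\mathrm{pr}_2}>> X \\
@VVV @V{\mu}VV @VVV \\
* @<<< X @>>> *.
\end{CD}
\end{equation*}
Both squares are cartesian, because the shearing maps are equivalences.
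By descent in the $\infty$-topos of Nisnevich sheaves, the fiber of $X * X \to \Sigma X$ is $X$.
This remains true after motivic localization, by (M2).

The inclusion $X \to X*X$ is null, so the connecting map $\Omega\Sigma X \to X$ has a section $s$.
The long exact sequence of homotopy sheaves therefore splits.
It shows that the loop product of $s$ and $\Omega h$ is an equivalence $X \times \Omega(X*X) \to \Omega\Sigma X$.
\end{proof}

\end{document}
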